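\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}

\title[Kolmogorov pseudo-rotations]{Kolmogorov pseudo-rotations in dimension at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

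\begin{abstract}
We construct $C^\infty$ Hamiltonian diffeomorphisms of $\CP^n$, $n\ge3$, that have exactly $n+1$ periodic points and are Kolmogorov automorphisms for the volume. Thus they are mixing of all orders, and each of their nontrivial factors has positive entropy. Such pseudo-rotations also exist on the closed ball and on every closed toric manifold of dimension at least six. They are limits of conjugates of a rigid rotation and can be taken arbitrarily $C^\infty$-close to it, for every angle in an explicit dense class of Brjuno--Liouville numbers.
\end{abstract}

\maketitle

\section{Introduction}

A pseudo-rotation has the same finite set of periodic points as an irrational rotation. The rigidity problem asks how much of the remaining dynamics of the rotation it must share. On the disk, Bramham \cite{Br} showed that some sequence of iterates converges uniformly to the identity when the rotation number is sufficiently Liouvillean. Avila--Fayad--Le Calvez--Xu--Zhang \cite{AFLXZ} extended this $C^0$-rigidity to all non-Brjuno rotation numbers. Liu--Wang--Yu \cite{LWY} constructed non-rigid $C^1$ examples for every Brjuno number, and $C^{1,\beta}$ examples for a subclass; see also \cite{WY}. In dimension two the failure of rigidity has a limit, since a smooth pseudo-rotation has zero entropy by Katok's theorem \cite{K80}.

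In higher dimensions, $C^0$-rigidity for exponentially Liouville rotation vectors is due to Ginzburg--G\"urel \cite{GG} on $\CP^n$. Joksimovi\'c--Seyfaddini \cite{JS} proved it for Anosov--Katok pseudo-rotations, that is, those which are $C^\infty$ limits of conjugates of elements of a torus action. They asked whether every Anosov--Katok pseudo-rotation is $C^0$-rigid, has zero topological entropy, and has subexponential derivative growth \cite[\S\S1.3--1.4]{JS}. These are cases of one question:
\begin{center}
\emph{How random can a smooth pseudo-rotation be?}
\end{center}
Le Roux--Seyfaddini \cite{LRS} obtained ergodic pseudo-rotations on all closed toric manifolds. \c Cineli \cite{Ci} obtained Hamiltonian diffeomorphisms of positive topological entropy that resemble pseudo-rotations in Floer theory, but have infinitely many periodic points.

Theorem~\ref{thm:main} shows that, from dimension six on, a pseudo-rotation may have no nontrivial factor of zero entropy. In particular, the three questions of \cite{JS} have negative answers.

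\subsection{Definitions and conventions}

Throughout, $n\ge3$, and $M$ is a closed connected toric symplectic $2n$-manifold or a closed round ball in $\mathbb C^n$. We scale the symplectic form so that the volume $\mu$ is a probability. Let $(R_t)_{t\in\T}$, $\T=\R/\Z$, be a circle subgroup of the acting torus with finitely many fixed points.

\begin{definition}
A \emph{pseudo-rotation} of $M$ is a $C^\infty$ Hamiltonian diffeomorphism whose periodic points are exactly the fixed points of $(R_t)$. There are $n+1$ of these on $\CP^n$, and only the center on the ball.
\end{definition}

\begin{definition}
The \emph{Pinsker algebra} $\Pi(F)$ of a $\mu$-preserving map $F$ is its largest invariant $\sigma$-algebra of zero entropy. The map is \emph{Kolmogorov} if $\Pi(F)$ is trivial.
\end{definition}

A Kolmogorov map is mixing of all orders, has countable Lebesgue spectrum, and has entropy $h_\mu(F)>0$; see \cite{Ro}.

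\begin{definition}
Let $p_j/q_j$ be the convergents of an irrational $\alpha$. We write $\alpha\in\cL$ if
\begin{equation}\label{eq:arith}
 \frac{\log q_{j+1}}{\log q_j}\longrightarrow\infty,
 \qquad \log q_{j+1}\le(\log q_j)^2\quad\text{for all large }j.
\end{equation}
\end{definition}

The class $\cL$ is dense and consists of Brjuno--Liouville numbers. For example, one may take $q_{j+1}\asymp q_j^{\,j}$.

The torus acts freely on an open set $M^\circ$ of full measure. We choose action-angle coordinates in which
\[
 M^\circ=\T\times X,\qquad R_t(\theta,r,x)=(\theta+t,r,x).
\]
Here $r$ generates $(R_t)$, the point $x=(\phi_1,s_1,\dots,\phi_{n-1},s_{n-1})$ lies in $T^*\T^{n-1}$, and $X$ is defined by requiring $(r,s_1,\dots,s_{n-1})$ to lie in an open convex polytope. We write $|\cdot|$ for Lebesgue measure. A Hamiltonian diffeomorphism is \emph{supported} in a set if a generating Hamiltonian is.

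\subsection{Main results}

\begin{theorem}\label{thm:main}
The manifold $M$ carries a Kolmogorov pseudo-rotation. In particular, for every $n\ge3$ there is a Kolmogorov $C^\infty$ Hamiltonian diffeomorphism of $\CP^n$ with exactly $n+1$ periodic points.
\end{theorem}

The examples occur arbitrarily close to rigid rotations, with the angle fixed.

\begin{theorem}\label{thm:local}
Let $\alpha\in\cL$. Every $C^\infty$ neighborhood of $R_\alpha$ contains a Kolmogorov pseudo-rotation which is a $C^\infty$ limit of symplectic conjugates of $R_\alpha$. All its iterates are nondegenerate.
\end{theorem}

\begin{corollary}\label{cor:dense}
Kolmogorov pseudo-rotations are dense in the $C^\infty$ closure of the set of symplectic conjugates of elements of the torus. In particular, they accumulate on the identity.
\end{corollary}

\subsection{Derivative growth and an open problem}

\begin{corollary}\label{cor:growth}
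Let $F$ be given by Theorem~\ref{thm:local}. Then $F^{q_j}\to\id$ in Hofer's metric, but $F$ is not $C^0$-rigid, and there is $\lambda>0$ such that $\frac1m\log\|DF^m(p)\|\to\lambda$ for almost every $p\in M$.
\end{corollary}

The restriction $n\ge3$ comes from Section~\ref{sec:tubes}, where disks of large area are embedded in small reduced spaces of the circle action. This is impossible when the reduced spaces are surfaces.

\begin{question}
Does $\CP^2$ carry a Kolmogorov pseudo-rotation? Can a pseudo-rotation be Bernoulli?
\end{question}

\subsection{Construction and proof strategy}

We work with limits of conjugates of $R_\alpha$ which, on most of $M$, are hyperbolic skew products over the rotation with two-dimensional fibers. The fibers will be the atoms of the Pinsker algebra. The aim is to merge them into larger and better distributed fibers while losing almost no entropy.

Section~\ref{sec:tubes} shows that almost all fibers of a packing can be moved to prescribed positions without cutting any of them, at polynomial cost in the width of a tower. Section~\ref{sec:towers} builds the conjugacies. An orbit applies a strongly expanding map in the first half of a tower and undoes it in the second. Very small random perturbations destroy this cancellation and pass the expansion on to the next tower. Section~\ref{sec:completion} computes the entropy and the Pinsker algebra of the limits. Section~\ref{sec:merge} performs the merging. Section~\ref{sec:proofs} shows that the progress made survives every sufficiently small perturbation that nearly preserves entropy, and concludes.

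The framework is that of Anosov--Katok \cite{AK}, with polynomial estimates in the spirit of Fayad--Saprykina \cite{FS}. Perturbations that cancel along rotation towers appear in \cite{Re,BCL,LWY}. Concatenating hyperbolic products at small angles goes back to work on matrix cocycles by Young \cite{Yo} and Wang--You \cite{WaYo}, and averaging over rotations to bound exponents goes back to Herman \cite{He}. Proposition~\ref{prop:rearrange} is a version, for families of disks, of Katok's lemma on permuting small cubes \cite{K73}. The tubes are a form of symplectic wrapping; see \cite{Sch}.

From now on $\alpha\in\cL$ is fixed and $R=R_\alpha$. Let $\cD$ be the $C^\infty$ closure of the set of maps $HRH^{-1}$, with $H$ symplectic and compactly supported in $M^\circ$. Fix a complete metric $\dist$ on $\cD$. Elements of $\cD$ agree with $R$ to infinite order on $M\setminus M^\circ$. They are Hamiltonian because $H^1(M;\R)=0$. If $M$ is a ball, they extend by $R$ to a projective space containing it, so results for closed manifolds apply.

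\section{Linear tubes and polynomial rearrangement}\label{sec:tubes}

Let $D=[0,1]\times[0,v]$, with coordinates $z=(z_1,z_2)$. Write $y=(y_0,y_1,y_2,y_*)\in\R^3\times\R^{2n-6}$. For $0<a<1$ and $d>0$, define $e_{a,d}(y,z)=(r,x)$ by
\begin{equation}\label{eq:tube}
\begin{gathered}
 r=y_0,\qquad (\phi_1,\phi_2)=(daz_1,\ az_1+y_1),\\
 (s_1,s_2)=\Bigl(\frac{z_2/a-y_2}{d},\ y_2\Bigr),\qquad (\phi_3,s_3,\dots)=y_*.
\end{gathered}
\end{equation}
The form $s_1\,d\phi_1+s_2\,d\phi_2$ pulls back to $z_2\,dz_1+y_2\,dy_1$. Hence $\id_\T\times e_{a,d}$ is symplectic, with $\theta$ conjugate to $y_0$.

\begin{definition}
A \emph{tube} with fiber $D$ is an injective map $Q\times D\to X$, where $Q\subset\R^{2n-3}$ is a closed box, given by some $e_{a,d}$ followed by a translation. It extends injectively to a neighborhood of $Q\times D$.

A \emph{packing} $e:Y\times D\to X$ is a finite family of tubes with disjoint images. Its \emph{base} $Y$ is the disjoint union of their boxes. Its \emph{deficit} is $\df(e)=1-|Y||D|>0$.
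\end{definition}

\begin{lemma}\label{lem:fill}
For every $D$ there are packings of arbitrarily small deficit.
\end{lemma}

\begin{proof}
Let $d$ be an integer and let $y_1$ range over $[0,a/d]$. If two pairs $(z_1,y_1)$ give the same $(\phi_1,\phi_2)\in\T^2$, their $y_1$-coordinates differ by an element of $\frac1d\Z$. They are therefore equal, and then so are the $z_1$-coordinates. The image has area $a^2$.

Let the other angles range over $[0,a]$, and the action coordinates of $y$ over short intervals. The resulting image is the product of a subset of $\T^{n-1}$ of measure $a^{n-1}$ with a parallelepiped of actions. For large $d$ this parallelepiped is small, so disjoint translates of it fill most of the polytope. Take $a$ close to one.
\end{proof}

\begin{definition}\label{def:adm}
A map $\sigma:Z\to X$, with $Z\subset X$ compact, is \emph{admissible} if for every $\delta>0$ there are $\delta'>0$, a compact $Z'\subset X$, and Hamiltonian diffeomorphisms $\psi_\tau$, $0<\tau\le1$, supported in $[\delta'\tau,(1-\delta')\tau]\times Z'$, such that
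\[
 \psi_\tau=\id\times\sigma\ \text{ on }[\delta\tau,(1-\delta)\tau]\times Z,
 \qquad \|\psi_\tau^{\pm1}\|_{C^k}\le C_k\tau^{-C_k}\ \text{ for all }k.
\]
We call $[\delta\tau,(1-\delta)\tau]$ the \emph{plateau}.
\end{definition}

Restrictions, inverses and compositions of admissible maps are admissible. We use two standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item In an open planar rectangle, finitely many disjoint closed rectangles can be translated onto any disjoint translates by a compactly supported Hamiltonian diffeomorphism. This follows from Moser's argument.
\item On a product, the flow of $\chi(p)G_\lambda(x)$, $0\le\lambda\le1$, preserves $\chi$. Its time-one map is
\[
 (p,x)\longmapsto\bigl(\varphi_\chi^{\,T(\chi(p),x)}(p),\ g_{\chi(p)}(x)\bigr).
\]
Here $\varphi_\chi$ is the flow of $\chi$, the map $g_c$ is the time-one map of $cG_\lambda$, and $T$ is a smooth function determined by $G$.
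\end{enumerate}

\begin{lemma}\label{lem:moves}
Let $I$ be an open interval and $Z\subset T^*\T^{n-1}$ a compact set with $\overline I\times Z\subset X$. Let $I_0\subset I$ be a finite union of disjoint closed intervals. The following maps, extended by the identity to any compact subset of $X\setminus(I\times Z)$, are admissible.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\id\times g$ on $I_0\times Z$, where $g$ is Hamiltonian and supported in $Z$. The bounds are uniform for $C^\infty$-bounded families of Hamiltonians.
\item $\iota\times\id$ on $I_0\times Z_0$, where $Z_0\subset\operatorname{int}Z$ is compact and $\iota:I_0\to I$ is injective and is a translation on each component.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\vartheta=\theta/\tau$. For (i), identify $(0,1)\times I$ symplectically with an open disk. Choose a compactly supported radial cutoff $\chi$ equal to one near $[\delta,1-\delta]\times I_0$. Use the Hamiltonian $\chi(\vartheta,r)G_\lambda(x)$, where $G$ generates $g$. In the coordinates $(\vartheta,r,x)$ its time-one map is given by (F2) with $T/\tau$ in place of $T$. The flow of $\chi$ is a twist, so its derivatives grow polynomially in time.

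For (ii), let $G_\lambda(\vartheta,r)$ generate a map of $(0,1)\times I$ equal to $\id\times\iota$ on $[\delta,1-\delta]\times I_0$, as in (F1). Use $\tau G_\lambda(\vartheta,r)\chi(x)$, where $\chi$ is supported in $Z$ and equals one near $Z_0$. In the coordinates $(\vartheta,r,x)$ the vector field is bounded in every $C^k$, uniformly in $\tau$.
\end{proof}

\begin{proposition}\label{prop:rearrange}
Let $e,e'$ be packings with the same base $Y$ and the same fiber $D$. For every $\gamma>0$ there is a finite union $Y_0\subset Y$ of disjoint boxes, with $|Y\setminus Y_0|<\gamma$, such that $e'e^{-1}$ is admissible on $e(Y_0\times D)$.
\end{proposition}

\begin{proof}
Write $e\sim e'$ when the conclusion holds. This is an equivalence relation, and in proving it we may first discard an arbitrarily small part of the base.

\emph{Step 1: permutations inside a tube.} Divide the base of a tube into a grid of congruent boxes and shrink each slightly. Every permutation of these boxes by translations, acting trivially on $z$, is admissible. It remains so when extended by the identity to a compact set disjoint from the tube.

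It suffices to exchange two neighbors. If they differ in $y_0$, use Lemma~\ref{lem:moves}(ii). Otherwise exchange their projections to the relevant symplectic coordinate plane by (F1), multiply the Hamiltonian by a cutoff in the remaining coordinates of $x$, and use Lemma~\ref{lem:moves}(i). The supports can be kept close to the product of $D$ with the convex hull of the two boxes, so the other boxes are fixed.

\emph{Step 2: moving one thin tube.} Let $e_0,e_1$ be tubes whose base $Q$ is a cube centered at $0$. Put $\pi=(r,s_2):X\to\R^2$. On every tube, $\pi$ equals $(y_0,y_2)$ up to a translation; in particular it is constant on fibers.

For all $a,d$, the map \eqref{eq:tube} is injective on $\{0\}\times D$, because $\phi_2$ determines $z_1$ and $s_1$ determines $z_2$. The actions of this disk fill a segment of length $v/(ad)$. We can therefore join $e_0$ to $e_1$ by translates of maps $e_{a,d}$ that embed $\{0\}\times D$ in $X$: make $d$ large, adjust $a$, translate, and decrease $d$. Choose the translation to consist of finitely many segments, on each of which either $r$ or $x$ is constant. The image under $\pi$ of the moving disk is a polygonal path $\Gamma$.

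On a part of the path where $r$ is constant, we have an isotopy of symplectic embeddings of a contractible neighborhood of the disk into $T^*\T^{n-1}$. It is generated by a Hamiltonian, which we cut off near the moving disk, and Lemma~\ref{lem:moves}(i) applies. On the other parts Lemma~\ref{lem:moves}(ii) applies. Thus, for each neighborhood $U$ of $\Gamma$, there is a cube $Q_*$ centered at $0$ such that $e_1e_0^{-1}$ is admissible on $e_0(Q_*\times D)$. It remains so when extended by the identity to a compact set disjoint from $\pi^{-1}(U)$.

\emph{Step 3: replacing a tube.} Suppose that $e_0$ belongs to a packing and that $e_1$ is disjoint from this packing. We claim that replacing $e_0$ by $e_1$ gives an equivalent packing.

Take $U$ of small area. Choose a fine grid in $Q$ whose central cube lies in $Q_*$. Discard the cubes whose image under $e_0$ or $e_1$ meets $\pi^{-1}(U)$. In the other tubes, retain finitely many boxes that avoid $\pi^{-1}(U)$. The discarded measure can be made arbitrarily small.

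Now treat the retained cubes of $Q$ one at a time. Exchange the cube with the central cube of $e_0$, apply Step 2, and exchange the central cube of $e_1$ with the required one. These three moves fix all other retained pieces, which proves the claim.

\emph{Step 4: the general case.} By compactness, $e$ and $e'$ miss a set $\{r<r_*\}$ of some volume $3\varepsilon>0$. Cut $X$ by levels of $r$ into layers of volume less than $\varepsilon$. Take a packing $e''$ with fiber $D$ and deficit less than $\varepsilon$. After subdividing and discarding a little, we may assume that all tubes of the three packings have congruent cubes as bases, and that each lies in one layer.

Process the layers in increasing order of $r$. Using Step 3, replace each tube of $e$ in the current layer by a vacant tube of $e''$ in a lower layer. To see that one is available, let $V$ be the volume of the layers up to and including the current one. The tubes of $e$ in these layers have volume at most $V-3\varepsilon$. The tubes of $e''$ in the lower layers have volume greater than $V-2\varepsilon$, and they are disjoint from all unprocessed tubes.

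Hence $e$, and likewise $e'$, is equivalent to a packing made of some, but not all, of the tubes of $e''$. Using a vacant tube, any two such arrangements are connected by the moves of Step 3.
\end{proof}

\section{Rotation towers and stored expansion}\label{sec:towers}

Put $\eta_j=q_j\alpha-p_j$ and $\tau_j=(1-1/q_j)|\eta_{j-1}|$. Recall that
\[
 (q_j+q_{j+1})^{-1}<|\eta_j|<q_{j+1}^{-1},
\]
and that the points $i\alpha$, $0\le i<q_j$, are $|\eta_{j-1}|$-separated. So the first $q_j$ iterates of an interval of length $\tau_j$ are disjoint. For large $j$ their total length is at least $1-2/q_{j-1}$.

Let $D^{(j)}$ be the set of points of $D$ at distance at least $1/q_j$ from $\partial D$. Let $Y^{(j)}$ be obtained by enlarging each box $Q$ of $Y$ by $1/q_j$ on all sides, to a box $Q^{(j)}$. For an area-preserving diffeomorphism $w$ of $D$, set
\[
 \ell(w)=\int_D\log\|Dw\|.
\]
Then $\ell(w^{-1})=\ell(w)\ge0$ and $\ell(ww')\le\ell(w)+\ell(w')$.

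\subsection{Random letters}

Let $\epsilon_j=\exp(-(\log q_{j+1})^2)$ and identify $\R^2$ with $\mathbb C$. Choose $(\varphi,\zeta)$ uniformly in $[-\epsilon_j,\epsilon_j]\times\{|\zeta|\le\epsilon_j\}$. The motion $z\mapsto e^{i\varphi}(z-\zeta)$ is generated by a polynomial of degree at most two with coefficients $O(\epsilon_j)$. Cut this polynomial off between the distances $1/(3q_j)$ and $1/(2q_j)$ from $\partial D$. The resulting Hamiltonian $G$ satisfies $\|G\|_{C^k}\le C_k\epsilon_jq_j^k$. We call its time-one map $g$ a \emph{letter} of level $j$.

\begin{lemma}\label{lem:letter}
There is $C=C(D)$ such that, for large $j$, every area-preserving diffeomorphism $w$ supported in $D^{(j)}$, and every measurable unit vector field $\xi$ on $D$,
\[
 \E\int_D\log|D(wg)\xi|\ge\ell(w)-C\log(1/\epsilon_j).
\]
\end{lemma}

\begin{proof}
Change variables to $z'=g(z)$. For $z'\notin D^{(j)}$ the integrand is at least $-1$. For $z'\in D^{(j)}$ we have $z=e^{-i\varphi}z'+\zeta$, and the integrand is at least
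\[
 \log\|Dw(z')\|+\log\bigl|\cos\bigl(\varphi+\arg\xi(z)-\vartheta(z')\bigr)\bigr|,
\]
where $\vartheta(z')$ is a most expanded direction of $Dw(z')$.

For fixed $z'$, the pair $(\varphi,z)$ has density $(2\pi\epsilon_j^3)^{-1}$ on a subset of $[-\epsilon_j,\epsilon_j]\times\{|z-z'|\le C\epsilon_j\}$. The second term is nonpositive, so we bound its expectation from below by integrating over this whole product. For each $z$, its integral in $\varphi$ is at least $-C\epsilon_j\log(1/\epsilon_j)$. The estimate follows.
\end{proof}

\subsection{The inductive step}

\begin{definition}
A \emph{state} of level $j$ for a packing $e$ consists of a Hamiltonian diffeomorphism $H$ compactly supported in $M^\circ$, a closed interval $J$ of length $\tau_j$, an integer $0<t<q_j$, and a Hamiltonian diffeomorphism $w_Q$ supported in $D^{(j)}$ for each box $Q$. We require that $H=\id$ on $J\times X$, and that
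\[
 H(\theta,e(y,z))=(\theta,e(y,w_Qz))
 \qquad(\theta\in J+t\alpha,\ y\in Q^{(j)},\ z\in D).
\]
The intervals $J$ and $J+t\alpha$ are the \emph{stations}. The \emph{map} of the state is $f=HRH^{-1}$, and the \emph{rate} of $Q$ is $\ell(w_Q)/q_j$.
\end{definition}

The \emph{data} of a step are a packing $e'$ with the same base and fiber as $e$, a small $\delta\ge0$, and fiber maps $u_1,\dots,u_L$, which may depend on $Q$. The maps
\[
 \sigma_l:e'(y,z)\longmapsto e(y,u_lz)
\]
must be admissible over a fixed neighborhood of $Y$. We use three kinds of steps.
\begin{itemize}
\item An \emph{idle} step has $e'=e$, $L=1$, $u_1=\id$, $\delta=0$ and $\psi_\tau=\id$.
\item A \emph{transfer} step has $L=1$, $u_1=\id$ and $\delta>0$.
\item A \emph{stirring} step has $e'=e$ and $\delta>0$. The $u_l$ are independent random maps, generated by a $C^\infty$-bounded family of Hamiltonians with common compact support in $\operatorname{int}D$. By Lemma~\ref{lem:moves}(i), the $\sigma_l$ are admissible with uniform bounds, and with supports in any prescribed neighborhood of the packing.
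\end{itemize}

\begin{proposition}\label{prop:step}
Fix the data of a step and put $\kappa_j=2\delta+10/q_{j-1}$. For large $j$, every state $(H,J,t,w)$ of level $j$ for $e$ gives a random state $(H',J',t',w')$ of level $j+1$ for $e'$ with the following properties. The constants and the lower bound on $j$ do not depend on the state.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\|f'f^{-1}-\id\|_{C^k}=O(q_j^{-A})$ for all $k,A$. The map $f'f^{-1}$ is supported over the old stations, and both new stations lie in $J$.
\item $H^{-1}H'$ moves $\theta$ by at most $1/q_j$. There are a set $E_j\subset\T$ with $|E_j|\ge1-\kappa_j$, and area-preserving diffeomorphisms $b_j(\theta)$ of $D$, depending on $Q$, such that
\[
 H^{-1}H'(\theta,e'(y,z))=(\theta,e(y,b_j(\theta)z))\qquad(\theta\in E_j,\ y\in Q^{(j+1)}).
\]
\item Over $J'+t'\alpha$, the map $H'$ is the identity outside $e'(Y^{(j)}\times D)$.
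\item For each $Q$, with probability at least $2/3$, the old and new rates satisfy
\[
 c'\ge(1-\kappa_j)c-\rho_j,\qquad \rho_j=C(D)\frac{(\log q_{j+1})^2}{q_j}.
\]
\end{enumerate}
\end{proposition}

Random choices for different boxes are independent. We always fix an outcome satisfying (d) for every box.

\begin{proof}
Write $q=q_j$ and $\eta=\eta_j$.

\emph{The slow conjugacy.} Divide $J$ into $2L$ intervals of length $\tau=\tau_j/(2L)$, numbered in the direction of $\eta$. Over the intervals $l$ and $2L+1-l$, place translates of the map $\psi_\tau$ associated with $\sigma_l$. Let $\psi$ be the product of these maps, and put
\[
 A=\prod_{0\le i<q}R^i\psi R^{-i},\qquad K=HA.
\]
The factors of $A$ have disjoint supports, and cancellation gives
\begin{equation}\label{eq:comm}
 ARA^{-1}R^{-1}=\psi R_\eta\psi^{-1}R_{-\eta}.
\end{equation}
Since $|\eta|/\tau\to0$, this map is supported over $J$, where $H=\id$. Hence it also equals $KRK^{-1}f^{-1}$. Its $C^k$ distance to the identity is $O(|\eta|q^{C_k})$, which is $O(q^{-A})$ for every $A$ by \eqref{eq:arith}.

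\emph{The next tower.} Starting at one end of $J$, cut out $\nu=\lfloor\tau_j/|\eta|\rfloor$ consecutive open cells $\Delta+k\eta$, $0\le k<\nu$, of length $|\eta|$. The intervals $\Delta+i\alpha$, $0\le i<\nu q$, are disjoint, and $\nu q\le q_{j+1}$. Call the times $kq\le i<(k+1)q$ the $k$th \emph{passage}. It visits the stations at the times $kq$ and $kq+t$.

Put $N_0=\lfloor(1-2\delta)\nu/(2L)\rfloor-5$ and $N=LN_0$. Let $\Delta+k_*\eta$ be a cell nearest the midpoint of $J$. In each of the $2L$ plateaus, select $N_0+1$ consecutive cells, avoiding the cells $0$ and $k_*$. Over these last two cells, $\psi=\id$. Let $J'\subset\Delta$ be the concentric closed interval of length $\tau_{j+1}$, and let $t'=k_*q$. For large $j$,
\begin{equation}\label{eq:count}
 1-\kappa_j\le 2Nq\,\tau_{j+1}\le 2Nq/q_{j+1}\le1.
\end{equation}

The selected passages of each plateau contain $2N_0+2$ station visits. In the first $L$ plateaus, mark the first $2N_0$ of these visits. In the last $L$ plateaus, mark all but the first and the last. We obtain times $i_1<\dots<i_{4N}$, with $i_{2N}<t'<i_{2N+1}$. Over $\Delta+i_k\alpha$ and for $y\in Q^{(j)}$,
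\begin{equation}\label{eq:beta}
 K(\theta,e'(y,z))=(\theta,e(y,\beta_kz)),
\end{equation}
where $\beta_k$ is $u_l$ or $w_Qu_l$, according to the station and the plateau. The marking was chosen so that $\beta_{4N+1-k}=\beta_k$.

\emph{Insertion of the letters.} Fix $Q$ and write $w=w_Q$. Take a cutoff $\chi(\theta,y)$, compactly supported in the interior of $\Delta\times Q^{(j)}$ and equal to one near $J'\times Q^{(j+1)}$, with $\|\chi\|_{C^k}\le C_kq_{j+1}^{2k}$. Take independent letters $g_1,\dots,g_{2N}$, with Hamiltonians $G_k$. For $k\le2N$, let $\hat g_k$ be the time-one map of $\chi(\theta,y)G_k(z)$, and put $\hat g_{4N+1-k}=\hat g_k^{-1}$. In the coordinates of $e'$, define
\[
 V_i=\prod_{k:\,i_k\le i}\beta_k^{-1}\hat g_k\beta_k,
\]
with later factors on the left. By the symmetry of the $\beta_k$, we have $V_i=\id$ for $i\ge i_{4N}$. This cancellation is exact, including where $0<\chi<1$. Do this for all boxes, and set
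\[
 V=\prod_{0\le i<\nu q}R^iV_iR^{-i},\qquad H'=KV.
\]

Over $\Delta+i\alpha$, the map $VRV^{-1}R^{-1}$ equals $R^iV_iV_{i-1}^{-1}R^{-i}$. By \eqref{eq:beta}, conjugation by $K$ removes the maps $\beta_k$. Thus $f'(KRK^{-1})^{-1}$ is the product of the disjointly supported maps $R^{i_k}\hat g_kR^{-i_k}$, now read in the coordinates of $e$. Its $C^k$ distance to the identity is $O(\epsilon_jq_{j+1}^{C_k})$. Together with \eqref{eq:comm}, this proves (a).

Let $E_j$ be the union of the intervals $J'+i\alpha$ over the selected passages. Then (b) follows from \eqref{eq:count}, and from the fact that $A$ and $V$ preserve the sets $(J+i\alpha)\times X$, $0\le i<q$.

Over $J'$ we have $H'=\id$. Over $J'+t'\alpha$ we have $H'=V$. This proves (c) and shows that we have a state, with
\[
 w'=(u_L^{-1}W_Lu_L)\cdots(u_1^{-1}W_1u_1).
\]
Each $W_l$ is a product of $N_0$ factors of the form $(w^{-1}g_{2k})(wg_{2k-1})$.

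\emph{The rate.} Push a constant unit vector field through this product, normalizing after each factor. Each factor preserves area, and each letter is independent of the field that reaches it. Lemma~\ref{lem:letter} therefore gives
\[
 \E\,\ell(w')\ge2N\bigl(\ell(w)-C\log(1/\epsilon_j)\bigr).
\]
The bounded contribution of the $2L$ maps $u_l^{\pm1}$ is absorbed because $N\to\infty$. On the other hand, $\ell(w')\le2N(\ell(w)+C)$ for every outcome. Markov's inequality for the difference of the two sides, and \eqref{eq:count}, give (d).
\end{proof}

\section{Completion and the Pinsker algebra}\label{sec:completion}

A \emph{completion} of a state of level $m$ is an infinite sequence of idle and stirring steps starting from it, subject to three conditions. Writing $H_j,J_j,t_j,w_{j,Q},f_j$ for the successive objects, we require:
\begin{itemize}
\item $\sum\kappa_j<\infty$;
\item $\sum\|f_{j+1}f_j^{-1}-\id\|_{C^k}<\infty$ for every $k$;
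\item the supports of $H_j^{-1}H_{j+1}$ lie in compact $R$-invariant sets $U_j\subset M^\circ$ that decrease to $\T\times e(Y\times D)$.
\end{itemize}
We also call $F=\lim f_j\in\cD$ a completion.

Idle steps satisfy these conditions by Proposition~\ref{prop:step}, and so do stirring steps with summable $\delta$'s and shrinking supports, performed at sufficiently sparse levels. We always choose the levels sparse enough for the bounds in the proof of (a) to be summable. If $m$ is large, then $\sum\kappa_j$, $\sum\rho_j$ and the total perturbation can be made arbitrarily small. Put
\[
 \Theta_m=\bigcap_{j\ge m}E_j,\qquad\text{so that }|\Theta_m|\to1 .
\]

\begin{proposition}\label{prop:complete}
A completion $F$ is a pseudo-rotation, and the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For each box $Q$ there is a smooth area-preserving skew product $S_Q$ on $\T\times D$ over $\theta\mapsto\theta+\alpha$. Let $S$ act on $\T\times Y\times D$ by $S_Q\times\id_Q$ over $Q$. There is a measure-preserving injection $\Psi:\T\times Y\times D\to M$, defined for almost every $\theta$, with $F\Psi=\Psi S$. For large $m$ and $\theta\in\Theta_m$,
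\begin{equation}\label{eq:fiber}
 \Psi(\{(\theta,y)\}\times D)=H_m(\{\theta\}\times e(\{y\}\times D)),
\end{equation}
and both parametrizations induce the same area measure.
\item The limits $c_Q=\lim\ell(w_{j,Q})/q_j$ exist. The top Lyapunov exponent of $S_Q$ has integral $2c_Q$ over $\T\times D$, and
\begin{equation}\label{eq:entropy}
 h_\mu(F)=2\sum_Q|Q|\,c_Q.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Outside a compact subset of $M^\circ$ we have $F=R$. By Proposition~\ref{prop:step}(b), the functions $\theta\circ H_j^{-1}$ converge uniformly on $M^\circ$. The limit semiconjugates $F$ to an irrational rotation, so $F$ has no periodic point in $M^\circ$.

(i) Fix $Q$. At the starting level $m$, choose a smooth loop $B_m(\theta)$ of Hamiltonian diffeomorphisms supported in $D^{(m)}$, equal to $\id$ and to $w_{m,Q}$ on the two stations. Repeat all the steps on $\T\times D$, starting from $(\theta,z)\mapsto(\theta,B_m(\theta)z)$. Use the same letters, maps $u_l$ and plateaus, but cutoffs in $\theta$ alone. This produces loops $B_j$ with $B_{j+1}=B_jb_j$ on $E_j$. The computations proving Proposition~\ref{prop:step}(a) apply unchanged. Hence the maps
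\[
 S_j(\theta,z)=\bigl(\theta+\alpha,\ B_j(\theta+\alpha)B_j(\theta)^{-1}z\bigr)
\]
converge smoothly to a skew product $S_Q$. Its fiber maps extend smoothly by the identity outside $D$.

The volume-preserving embedding
\[
 \Psi_j(\theta,y,z)=H_j\bigl(\theta,e(y,B_j(\theta)^{-1}z)\bigr)
\]
conjugates $S_j\times\id$ to $f_j$. By Proposition~\ref{prop:step}(b), $\Psi_{j+1}=\Psi_j$ over $E_j$. Define $\Psi=\Psi_m$ over $\Theta_m$. If $\theta$ and $\theta+\alpha$ lie in $\Theta_m$, then $f_j\Psi_m=\Psi_m(S_j\times\id)$ over $\theta$ for all $j\ge m$. Letting $j\to\infty$ proves (i).

(ii) Let $\Lambda$ be the integral of the top exponent of $S_Q$, and let $D^v$ denote the derivative along fibers. All perturbations made from level $j$ on are supported over the stations of level $j$, and their composition has bounded derivative. Let $\theta,\theta+\eta_j\in J_j$. The fiber maps of $S_Q$ from $\theta$ to $\theta+t_j\alpha$, and from there to $\theta+q_j\alpha$, are then $w_{j,Q}$ and $w_{j,Q}^{-1}$, each followed by a map with bounded derivative. These orbit segments cover all of $\T$ except a set of measure $o(1)$. Subadditivity gives
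\[
 \Lambda\le2\tau_j\ell(w_{j,Q})+o(1).
\]

Conversely, for each fixed $T$ and all $t$,
\[
 \log\|D^vS_Q^t(p)\|\le\frac1T\sum_{0\le i<t}\log\|D^vS_Q^T(S_Q^ip)\|+CT.
\]
Integrate this over the initial points of the same disjoint orbit segments. We obtain
\[
 \limsup_j2\tau_j\ell(w_{j,Q})\le\frac1T\int_{\T\times D}\log\|D^vS_Q^T\|.
\]
The right-hand side tends to $\Lambda$ as $T\to\infty$. Hence $c_Q$ exists and $\Lambda=2c_Q$.

On the invariant set $H_j(M\setminus U_j)$ we have $F=f_j$, which has zero entropy. These sets increase, miss the image of $\Psi$, and have measures tending to $\df(e)$. Pesin's formula \cite{Pe} for the maps $S_Q$ now gives \eqref{eq:entropy}.
\end{proof}

Call a completion \emph{positive} if $c_Q>0$ for every $Q$. We next use stirring steps to make whole fibers into Pinsker atoms. Write $\hat u=u\times u$, and use normalized area on $D^2$.

\begin{lemma}\label{lem:pairs}
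For each $L$ there is a random map $u$, of the kind allowed in a stirring step, such that $\|\E(\varphi\circ\hat u)\|_{L^1}\le\|\varphi\|_\infty/L$ for every bounded function $\varphi$ of mean zero on $D^2$.
\end{lemma}

\begin{proof}
In a rectangle, take a fine grid and shrink its cells slightly. Apply a uniformly random permutation of the shrunken cells, using (F1). Then apply a translation uniformly distributed over one unshrunken cell centered at the origin, with its Hamiltonian cut off near the boundary. For a point in a shrunken cell, the law of its image dominates the uniform law outside a thin boundary layer. It is thus close to uniform in total variation.

Now take a fine grid of slightly shrunken cells in $D$. Apply independent copies of the preceding map inside these cells, and then permute the cells uniformly at random. For all pairs of points outside a set of arbitrarily small measure, the law of the image pair is arbitrarily close to uniform in total variation. This implies the estimate.
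\end{proof}

\begin{proposition}\label{prop:pinsker}
Every state of sufficiently large level has a completion with the following property: if it is positive, then $\Pi(S)$ is the $\sigma$-algebra of the coordinates $(\theta,y)$. The total perturbation and $\sum\kappa_j$ can be made arbitrarily small if the level is large enough.
\end{proposition}

\begin{proof}
Fix $Q$. Let $\hat S$ be the map induced by $S_Q$ on pairs of points in a common fiber, that is, on $\T\times D^2$. We first arrange that $\hat S$ is ergodic.

Choose continuous functions $\varphi_L$ with mean zero on each fiber, whose span is $L^2$-dense among such functions. Assume that $|\varphi_L|\le1$ and that each function occurs for infinitely many $L$. At a very large level $j=j(L)$, perform a stirring step with very small $\delta$, using $L$ independent copies of the map of Lemma~\ref{lem:pairs}. All other steps are idle. On $J_{j+1}\times D^2$, with normalized measure, consider
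\[
 \Sigma=\sum_{0\le i<t_{j+1}}\varphi_L\circ\hat S^i .
\]
Later steps do not change $\Sigma$, because they only alter the map on arrival at the stations of level $j+1$.

Let $\Sigma_l$ be the contribution of the selected passages of plateau $l\le L$. Then $|\Sigma_l|\le q_{j+1}/L$, and the remaining terms contribute at most $\kappa_jq_{j+1}$. The fiber map from time $0$ to a time in these passages is a composition of three maps. The first depends only on the letters and on $u_1,\dots,u_{l-1}$. The second is $u_l$. The third does not depend on any of $u_1,\dots,u_L$. All three preserve area.

Condition on the letters and on $u_1,\dots,u_{l-1}$, and apply Lemma~\ref{lem:pairs} for each $\theta$. This gives $|\E\langle\Sigma_k,\Sigma_l\rangle|\le q_{j+1}^2/L^3$ for $k<l$. Hence
\[
 \E\Bigl\|\sum_l\Sigma_l\Bigr\|_{L^2}^2\le\frac{2q_{j+1}^2}{L}.
\]
By Markov's inequality, some outcome satisfies both Proposition~\ref{prop:step}(d) and
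\begin{equation}\label{eq:sum}
 \|\Sigma\|_{L^1}\le\bigl(\sqrt{6/L}+\kappa_j\bigr)q_{j+1}.
\end{equation}
We choose such an outcome for each box.

Let $\xi$ be a bounded real $\hat S$-invariant function of mean zero. The fiber integrals of $\xi$ and $\xi^2$ are constant in $\theta$. Let $\mathcal T_L$ be the union of the first $t_{j+1}$ iterates of $J_{j+1}\times D^2$. Its measure tends to $1/2$, so $\int_{\mathcal T_L}\xi^2\to\frac12\|\xi\|_{L^2}^2$. By invariance and \eqref{eq:sum}, $\int_{\mathcal T_L}\xi\varphi_L\to0$.

We may take the $\varphi_L$ to be normalizations of an $L^2$-dense sequence of continuous functions $\varphi$ with mean zero on each fiber. For each such $\varphi$ the two limits give
\[
 \tfrac12\|\xi\|_{L^2}^2\le\|\xi\|_{L^2}\|\xi-\varphi\|_{L^2}.
\]
Thus $\xi=0$, and $\hat S$ is ergodic.

Suppose now that $c_Q>0$. The map $S_Q$ is ergodic, so it has one positive and one negative exponent almost everywhere. Its stable and unstable curves lie in the fibers, and we apply the Hopf argument there.

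By \cite[Theorem B]{LY}, the Pinsker algebra coincides modulo null sets with the algebra of measurable unions of stable manifolds, and likewise of unstable manifolds. Choose a function $\xi_0$ generating $\Pi(S_Q)$, and a set $Z$ of full measure on which $\xi_0$ is constant along both. In almost every fiber, a Pesin block has a subset of positive area on which any local unstable curve crosses any local stable curve. Both laminations are absolutely continuous in the fiber: their conditional measures are equivalent to length, and their holonomies preserve null sets \cite[Chapter III]{LQ}, \cite{KL}. So for almost every pair $p,p'$ in this subset, the crossing point belongs to $Z$, and $\xi_0(p)=\xi_0(p')$.

The set of pairs in a common Pinsker atom is therefore an $\hat S$-invariant set of positive measure, and hence of full measure. Thus $\Pi(S_Q)$ is the algebra of $\theta$. The Pinsker algebra of a product is the product of the Pinsker algebras, which gives the assertion for $S$.
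\end{proof}

\section{Merging the fibers}\label{sec:merge}

A \emph{model} is a conjugate of a positive completion by a symplectomorphism compactly supported in $M^\circ$. Its deficit is that of its packing. Models are pseudo-rotations and belong to $\cD$.

\begin{proposition}\label{prop:merge}
Let $F$ be a model of deficit $\mathfrak d$, let $\cP$ be a finite measurable partition, and let $\varepsilon>0$. There is a model $\widetilde F$ of deficit less than $\varepsilon$ such that
\[
 \dist(\widetilde F,F)<\varepsilon,\qquad h_\mu(\widetilde F)>h_\mu(F)-\varepsilon,
\]
and, for every $P\in\cP$,
\[
 \bigl\|\E(\mathbf 1_P\mid\Pi(\widetilde F))-\mu(P)\bigr\|_{L^1}<2\mathfrak d+\varepsilon.
\]
\end{proposition}

\begin{proof}
The statement is invariant under conjugation, so let $F$ be a positive completion with packing $e:Y\times D\to X$. By approximation in $L^1$, we may replace the indicators by finitely many continuous functions $\varphi:M\to[0,1]$. Let $\gamma>0$ be small.

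\emph{Step 1: a well distributed family of fibers.} Choose $m_0$ with $\sum_{j\ge m_0}\kappa_j<\gamma$. Let $\bar\varphi(\theta,y)$ be the mean of $\varphi(H_{m_0}(\theta,e(y,z)))$ over $z\in D$. This function is continuous, and its mean over $\T\times Y$ differs from $\int\varphi\,d\mu$ by at most $\mathfrak d$.

Cover most of $Y$ by small disjoint congruent cubes. For a large $T$, divide each cube, up to thin gaps, into $T$ congruent boxes, and label them by the times $0,\dots,T-1$. We obtain disjoint congruent boxes $Y_1,\dots,Y_s$ with labels $k_1,\dots,k_s$, covering a fraction at least $1-\gamma$ of $Y$. By uniform continuity and unique ergodicity of the rotation, we can arrange that
\begin{equation}\label{eq:riemann}
 \Bigl|\frac1s\sum_{i=1}^s\bar\varphi(\theta+k_i\alpha,y_i)-\int\varphi\,d\mu\Bigr|\le\mathfrak d+3\gamma
 \qquad(\theta\in\T,\ y_i\in Y_i).
\end{equation}

\emph{Step 2: transfer into larger fibers.} Let $D'=[0,1]\times[0,1/|Y_1|]$. Then
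\begin{equation}\label{eq:fraction}
 1-\mathfrak d-\gamma\le s|D|/|D'|<1.
\end{equation}
Hence $D'$ contains $s$ disjoint translates $D_i=D+z^{(i)}$.

By Lemma~\ref{lem:fill} there is a packing $e':Y'\times D'\to X$ of deficit less than $\gamma$. Thus $(1-\gamma)|Y_1|<|Y'|<|Y_1|$. After replacing $Y'$ by a slightly smaller union of small cubes, we have injections $\iota_i:Y'\to Y_i$ that are translations on each cube. Consider the two packings
\[
 e_0(y,i,z)=e(\iota_iy,z),\qquad e_1(y,i,z)=e'(y,z+z^{(i)}),
\]
with base $Y'\times\{1,\dots,s\}$ and fiber $D$. By Proposition~\ref{prop:rearrange}, we may shrink $Y'$ again so that $e_0e_1^{-1}$ is admissible over a neighborhood of the base. We keep $\df(e')<\gamma$.

At a large level $m_1>m_0$, stop the construction of $F$ and regard its state as a state for $e_0$. Perform a transfer step to $e_1$ with small $\delta$, followed by idle steps. Let $F'$ be the resulting completion. From now on $H_j$ denotes its conjugacies, and $\Psi'$ its injection.

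If $m_1$ is large, then $\dist(F',F)<\gamma$. By Proposition~\ref{prop:step}(d), we can also ensure that each limiting rate is at least $1-\gamma$ times that of the corresponding box for $F$.

\emph{Step 3: shifting the parts in time.} The map $F_*=H_{m_1+1}^{-1}F'H_{m_1+1}$ preserves each of the disjoint compact sets
\[
 Z_i=\T\times e'\bigl(Y'^{(m_1+1)}\times D_i\bigr),
\]
and equals $R$ outside their union. Take a compactly supported Hamiltonian on $M^\circ$ that is independent of $\theta$ and equals $k_i\alpha r$ near $Z_i$. Its time-one map $\Phi_0$ commutes with $R$ and equals $R^{k_i}$ near $Z_i$.

Define $\Phi_1=F_*^{k_i}$ on $Z_i$ and $\Phi_1=\Phi_0$ elsewhere. This is a smooth symplectomorphism, since it equals $F_*^{k_i}$ on a whole neighborhood of $Z_i$. It commutes with $F_*$. Hence $\Phi=H_{m_1+1}\Phi_1H_{m_1+1}^{-1}$ commutes with $F'$, and acts as $F'^{k_i}$ on the fibers of $\Psi'$ with index $i$.

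\emph{Step 4: joining the parts.} By Proposition~\ref{prop:step}(c), the state of $F'$ at a large level $m_2$ is also a state for $e'$. The fiber map of a box $Q'\subset Y'$ is the product of the $s$ disjointly supported maps on the $D_i$, and its rate is the sum of their rates. Complete this state by Proposition~\ref{prop:pinsker}, obtaining $F''$. Put $\widetilde F=\Phi F''\Phi^{-1}$.

The map $\Phi$ was fixed before $m_2$ and commutes with $F'$. So for large $m_2$ we have $\dist(\widetilde F,F')<\gamma$. We can also ensure that each limiting rate of $F''$ is at least $1-\gamma$ times the corresponding sum for $F'$. In particular $\widetilde F$ is a model. The sets $\iota_i(Y')$ cover a fraction at least $1-2\gamma$ of $Y$, so \eqref{eq:entropy} gives
\[
 h_\mu(\widetilde F)\ge h_\mu(F)-C\gamma,
\]
with $C$ depending only on the completion $F$.

\emph{Step 5: the Pinsker atoms.} Let $\Theta$ be the intersection of all the sets $E_j$, $j\ge m_0$, occurring in the constructions of $F'$ and $F''$. We may assume that $|\Theta|>1-4\gamma$.

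Let $\theta\in\Theta$ and $y\in Y'$. By Proposition~\ref{prop:pinsker} and \eqref{eq:fiber}, the corresponding Pinsker atom of $F''$ is $H_{m_2}(\{\theta\}\times e'(\{y\}\times D'))$, with normalized area as conditional measure. Its part over $D_i$ is the fiber of $\Psi'$ over $(\theta,y,i)$. The map $\Phi$ carries this part, preserving area, to the fiber of $\Psi'$ over $(\theta+k_i\alpha,y,i)$. If $\theta+k_i\alpha\in\Theta$, repeated use of Proposition~\ref{prop:step}(b) identifies the latter with
\[
 H_{m_0}\bigl(\{\theta+k_i\alpha\}\times e(\{\iota_iy\}\times D)\bigr).
\]
So the mean of $\varphi\circ\Phi$ on this part is $\bar\varphi(\theta+k_i\alpha,\iota_iy)$.

Average over $i$, and integrate over $(\theta,y)$. The exceptional values of $\theta$ and $\theta+k_i\alpha$ contribute at most $8\gamma$. The complement of the fibers of $F''$ contributes at most $\gamma$. By \eqref{eq:riemann} and \eqref{eq:fraction},
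\[
 \Bigl\|\E(\varphi\circ\Phi\mid\Pi(F''))-\int\varphi\,d\mu\Bigr\|_{L^1}\le2\mathfrak d+13\gamma.
\]
Since $\Pi(\widetilde F)=\Phi\,\Pi(F'')$, a sufficiently small $\gamma$ gives the proposition.
\end{proof}

\section{Initial model and passage to the limit}\label{sec:proofs}

\begin{lemma}\label{lem:initial}
There are models arbitrarily close to $R$.
\end{lemma}

\begin{proof}
Take a tube whose base is centered at $0$ and contains the ball $|y|\le2\rho$, with $\rho<1/4$. Katok \cite{K79} constructed a smooth area-preserving disk map with positive exponent almost everywhere, agreeing with the identity to infinite order on the boundary. Placing a copy in $\operatorname{int}D$ and taking an iterate, we get a Hamiltonian diffeomorphism $g$ with $\ell(g^L)\ge L$ for all $L\ge1$. Let $G_\lambda$ be a compactly supported Hamiltonian generating it.

For large $j$, put $L=q_j$ and $J=[-\tau_j/2,\tau_j/2]$. Let $\chi=(\theta/\tau_j)^2+|y|^2$. Divide $[\rho^2,2\rho^2]$ into $L$ equal intervals $I_1,\dots,I_L$, in decreasing order. Let $\chi_i$ be a function of $\chi$ equal to one below $I_i$ and to zero above it, with $k$th derivative $O(L^k)$. Let $\psi_i$ be the time-one map of $\chi_iG_\lambda$. The flow of $\chi$ is a linear rotation in the coordinates $(\theta/\tau_j,y)$, with frequencies $O(q_j)$. By (F2), the maps $\psi_i^{\pm1}$ preserve $\chi$ and have $C^k$ norms polynomial in $q_j$.

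Put $\psi=\psi_L\cdots\psi_1$. Where $\chi\le\rho^2$, it equals $\id\times g^L$. Where $\chi\in I_i$, we have $\psi_k=\id$ for $k>i$ and $\psi_k=\id\times g$ for $k<i$. Consequently
\[
 r\circ\psi^{-1}-r=\sum_{i=1}^L(r\circ\psi_i^{-1}-r).
\]
So $r\circ\psi^{-1}$ has $C^k$ norms polynomial in $q_j$, although $\psi$ does not. This function generates the flow $\psi R_t\psi^{-1}$.

Put $H=\prod_{0\le i<q_j}R^i\psi R^{-i}$. By \eqref{eq:comm} and \eqref{eq:arith}, $HRH^{-1}\to R$ smoothly as $j\to\infty$. Shrink the base to a cube in $\{|y|\le\rho/2\}$, and choose $J'$ and $t'$ as in the proof of Proposition~\ref{prop:step}. This gives a state of level $j+1$ with fiber map $g^L$ and rate at least $q_j/q_{j+1}$.

Complete it by idle steps. We have $\prod_{i>j}(1-\kappa_i)\to1$, while \eqref{eq:arith} gives
\[
 \sum_{i>j}\rho_i\le C\sum_{i>j}\frac{(\log q_i)^4}{q_i}
 =O\Bigl(\frac{(\log q_j)^8}{q_{j+1}}\Bigr)=o\Bigl(\frac{q_j}{q_{j+1}}\Bigr).
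\]
For large $j$ the completion is therefore positive and close to $R$.
\end{proof}

For a finite partition $\cP$, let $H_\mu$ denote partition entropy and put
\[
 I(F,\cP)=H_\mu(\cP)-H_\mu(\cP\mid\Pi(F)).
\]
This vanishes exactly when $\cP$ is independent of $\Pi(F)$, and it does not decrease under refinement. We use the standard formula
\begin{equation}\label{eq:tail}
 H_\mu(\cP\mid\Pi(F))=\sup_{t\ge1}h_\mu(F^t,\cP).
\end{equation}
Indeed, conditioning on $\Pi(F)$ does not change $h_\mu(F^t,\cP)$, which gives one inequality. For the other, $h_\mu(F^t,\cP)\ge H_\mu(\cP\mid\bigvee_{i\ge t}F^{-i}\cP)$, and the tail algebra is contained in $\Pi(F)$.

\begin{lemma}\label{lem:stable}
The function $h_\mu$ is upper semicontinuous on $\cD$. Given $F\in\cD$, $\cP$ and $\varepsilon>0$, there is $\delta>0$ such that every $F'\in\cD$ with
\[
 \dist(F',F)<\delta,\qquad h_\mu(F')>h_\mu(F)-\delta
\]
satisfies $I(F',\cP)<I(F,\cP)+\varepsilon$.
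\end{lemma}

\begin{proof}
We use the following consequence of Yomdin's theory \cite{Ne,Bu}. Given a $C^\infty$ diffeomorphism $T$ of a closed manifold and $\gamma>0$, there are a $C^\infty$ neighborhood of $T$ and a number $\rho>0$ such that
\[
 h_\nu(T')\le h_\nu(T',\cQ)+\gamma
\]
for every $T'$ in this neighborhood, every $T'$-invariant probability $\nu$, and every finite partition $\cQ$ of diameter less than $\rho$. Since $h_\mu(T',\cQ)$ is an infimum of continuous functions of the $\mu$-preserving map $T'$, upper semicontinuity follows.

By \eqref{eq:tail}, choose $t$ such that $T=F^t$ satisfies $h_\mu(T,\cP)>H_\mu(\cP\mid\Pi(F))-\gamma$. Take $\cQ$ as above and refining $\cP$. By subadditivity,
\[
 h_\mu(T',\cQ)-h_\mu(T',\cP)=\inf_m\frac1mH_\mu\Bigl(\bigvee_{0\le i<m}T'^{-i}\cQ\Bigm|\bigvee_{0\le i<m}T'^{-i}\cP\Bigr).
\]
This difference is therefore also upper semicontinuous. For $T'=F'^t$ close to $T$ we obtain
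\[
 h_\mu(T',\cP)\ge h_\mu(T,\cP)+h_\mu(T')-h_\mu(T)-2\gamma
 \ge h_\mu(T,\cP)-t\delta-2\gamma.
\]
Apply \eqref{eq:tail} to $F'$, with $3\gamma+t\delta<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\cP_1,\cP_2,\dots$ be an increasing sequence of finite partitions generating the Borel algebra. Choose $\gamma_k>0$ such that $I(F,\cP_k)<1/k$ whenever
\[
 \|\E(\mathbf 1_P\mid\Pi(F))-\mu(P)\|_{L^1}<3\gamma_k\qquad\text{for all }P\in\cP_k.
\]
We construct models $F_k$ of deficit less than $\gamma_{k+1}$, with $I(F_k,\cP_k)<1/k$. Lemma~\ref{lem:initial} and two applications of Proposition~\ref{prop:merge} give $F_1$, as close to $R$ as we wish.

Suppose $F_k$ is given. It is a pseudo-rotation that equals $R$ near the fixed points. An isolated fixed point of a circle action has nonzero weights, so all iterates of $F_k$ are nondegenerate. Choose $\delta_k>0$, with $\delta_k<\delta_{k-1}/2$ if $k>1$, such that every $F\in\cD$ with $\dist(F,F_k)<\delta_k$ has the following two properties.
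\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Its points of period at most $k$ are exactly the fixed points of $(R_t)$.
\item If $h_\mu(F)>h_\mu(F_k)-\delta_k$, then $I(F,\cP_k)<1/k$.
\end{enumerate}
The first is possible by nondegeneracy and compactness, and the second by Lemma~\ref{lem:stable}. Proposition~\ref{prop:merge} then gives $F_{k+1}$ with the required properties and with
\[
 \dist(F_{k+1},F_k)<\delta_k/4,\qquad h_\mu(F_{k+1})>h_\mu(F_k)-\delta_k/4 .
\]

The sequence converges to some $F\in\cD$ with $\dist(F,F_k)<\delta_k$ for every $k$. By upper semicontinuity,
\[
 h_\mu(F)\ge\limsup_ih_\mu(F_i)>h_\mu(F_k)-\delta_k .
\]
By (i), $F$ is a pseudo-rotation. It has the same derivative as $R$ at the fixed points, so its iterates are nondegenerate. By (ii), $I(F,\cP_i)\le I(F,\cP_k)<1/k$ for all $k\ge i$. Thus $\Pi(F)$ is independent of every $\cP_i$, hence of itself, and so it is trivial. Taking $\delta_1$ small places $F$ in the prescribed neighborhood of $R$.
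\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:local} with any $\alpha\in\cL$. On $\CP^n$ one may use the circle action with weights $0,1,\dots,n$, and on the ball $R_t(z)=e^{2\pi it}z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
A circle subgroup has finitely many fixed points as soon as its direction avoids finitely many hyperplanes. The elements $R_\alpha$, $\alpha\in\cL$, of such subgroups are dense in the torus. Apply Theorem~\ref{thm:local} to them and conjugate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The Hofer norm is conjugation invariant and $C^\infty$-continuous. Hence the norm of $F^{q_j}$ equals that of $R_{\eta_j}$, which tends to zero; compare \cite{JS}. A mixing map is not $C^0$-rigid. Finally, $F$ is ergodic with positive entropy, so its top Lyapunov exponent is almost everywhere constant, and it is positive by Pesin's formula.
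\end{proof}

\end{document}
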